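\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\les}{\lesssim}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jxi}{\langle\xi\rangle}
\newcommand{\jeta}{\langle\eta\rangle}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title{On the global stability of steady states of quasilinear\\ Klein--Gordon equations with bound states}
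\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the energy criterion is sufficient for global nonlinear stability of steady states of variational quasilinear Klein--Gordon equations in three dimensional nontrapping media. The linearized operator may have any number of bound states, even infinitely many, and a threshold resonance. No Fermi golden rule or null condition is assumed, and the perturbation need not decay in time. This follows from an estimate which also holds for time dependent, nonvariational equations: a solution with small localized data stays uniformly small in $C^k$ for as long as its energy norm stays small.
\end{abstract}

\section{Introduction}

This paper concerns the long time regularity of small real solutions of the quasilinear Klein--Gordon equation
\begin{equation}\label{eq}
\begin{cases}
\pa_t^2u-2g^{j}(t,x,u')\pa_j\pa_tu-g^{jk}(t,x,u')\pa_j\pa_ku+u=f(t,x,u'),\\
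u(0)=u_0,\quad \pa_tu(0)=u_1,
\end{cases}
\end{equation}
where $x\in\R^3$ and $u'=(u,\pa_tu,\nabla u)\in\R^5$. The linear part is a possibly large perturbation of $\pa_t^2-\Delta+1$ which decays as $|x|\to\infty$. The quadratic terms are arbitrary.

\bigskip

When the equation does not depend on $(t,x)$, small localized data give global solutions by the theorems of S. Klainerman \cite{Kl} and J. Shatah \cite{Sh}. See \cite{IP}, \cite{HY}, \cite{XZ} for systems, weakly decaying data and low regularity. For variable coefficients, Oh-Pasqualotto-Tang \cite{OPT} recently developed a method for quasilinear Schr\"odinger equations, and they announce there its analogue for quadratic quasilinear Klein--Gordon equations. Their method allows obstacles and unstable trapping and gives sharp asymptotics. It takes integrated local energy decay and the absence of threshold resonances as hypotheses.

\bigskip

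For a massive field these hypotheses often fail. An attractive potential, or the linearization around a nontrivial steady state, can have eigenvalues below the continuous spectrum. The associated bound states are time periodic solutions of the linearized equation. Their fate under semilinear perturbations was studied by I. M. Sigal \cite{Si}, Soffer-Weinstein \cite{SW}, Bambusi-Cuccagna \cite{BC} and, for a quadratic nonlinearity, L\'eger-Pusateri \cite{LP}. The decay results in these works require finitely many eigenvalues, a regular threshold and a Fermi golden rule. Global existence is not at issue there, because the conserved energy controls the semilinear problem.

\bigskip

The energy does not control a quasilinear problem. Positivity of its second variation, the classical energy criterion, yields only conditional stability: the solution stays close to the steady state in the energy norm provided that it stays regular. See \cite[Section 6.6]{MH} and \cite{BMR} for discussions of this gap. Without a mass the gap cannot be closed, since arbitrarily small solutions of $(1+\pa_tu)\pa_t^2u=\Delta u$ blow up \cite{Jo}. With a mass but without dispersion, normal forms give long but finite lifespans \cite{De}. The global results for quasilinear equations quoted above all derive regularity from dispersive decay in time. As far as we know, small data global existence was open even for
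\begin{equation}\label{example}
(1+\pa_tu)\pa_t^2u-\Delta u+u+V(x)u=0,\qquad V\in C_c^\infty(\R^3),
\end{equation}
when $-\Delta+1+V$ is positive and has a single eigenvalue in $(0,1)$.

\bigskip

Here we show that, in a nontrapping medium, the energy criterion alone implies global existence and stability of smooth solutions. We write $\jx=(1+|x|^2)^{1/2}$ and use $z$ for the variable occupied by $u'$. The assumptions on \eqref{eq} are the following.

\begin{itemize}
\item[(H1)] Each coefficient $G\in\{g^j,g^{jk},f\}$ is real and smooth for $t\ge0$, $x\in\R^3$, $|z|\le z_*$. There are smooth functions $G_\infty(z)$ and $\rho>3/2$ such that
\[
|\pa_{t,x,z}^\alpha(G-G_\infty)|\le C_\alpha\jx^{-\rho}\quad\text{for all }\alpha .
\]
The matrix $g^{jk}$ is symmetric and uniformly positive definite, and
\[
f(t,x,0)=0,\qquad g^j_\infty(0)=0,\qquad g^{jk}_\infty(0)=\delta^{jk},\qquad f_\infty(z)=O(|z|^2).
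\]
\item[(H2)] The linearization at $u=0$ is uniformly nontrapping. That is, for every $r$ there is $T_r$ such that a null bicharacteristic which lies over $\{|x|\le r\}$ at a time $t_1\ge0$ lies over $\{|x|>r\}$ for all $t\ge t_1+T_r$.
\end{itemize}
Condition (H2) involves only $g^j(t,x,0)$ and $g^{jk}(t,x,0)$, and it is automatic when these are flat. The data belong to $H^\infty=\bigcap_sH^s$ and are measured by
\[
D_N=\|\jx^3u_0\|_{H^{N+1}}+\|\jx^3u_1\|_{H^N}.
\]

\begin{thm}\label{thm1}
Assume (H1) and (H2). There is $\gamma>1/2$, depending only on $\rho$, such that for every integer $k_0\ge1$ there exist $N$, $\ep_0>0$ and $C$ with the following property. Let $0<\ep\le\ep_0$, and let $u\in C^\infty([0,T];H^\infty)$ solve \eqref{eq} with $|u'|\le z_*$ and
\begin{equation}\label{hyp}
D_N\le\ep,\qquad \sup_{0\le t\le T}\|u'(t)\|_{L^2}\le\ep .
\end{equation}
Then
\begin{equation}\label{concl}
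\sum_{|\alpha|\le k_0}|\pa_x^\alpha u'(t,x)|\le C\ep\jx^{-\gamma},\qquad 0\le t\le T .
\end{equation}
The constants do not depend on $T$.
\end{thm}

\begin{remark}
Thus a solution with $D_N\le\ep_0$ cannot break down before its energy norm has grown to the fixed size $\ep_0$. No spectral assumption is made, and the coefficients need not converge or vary slowly as $t\to\infty$.
\end{remark}

We turn to steady states. Let $\cL(x,z)$ be a smooth Lagrangian such that, locally uniformly in $z$,
\[
|\pa^\alpha_{x,z}(\cL-\cL_\infty)|\le C_\alpha\jx^{-\rho},\qquad
\cL_\infty(u')=\tfrac12\big((\pa_tu)^2-|\nabla u|^2-u^2\big)+O(|u'|^3),
\]
where $\cL_\infty$ is smooth and $\rho>3/2$. Let $\Phi(x)$ be a static solution of the Euler--Lagrange equation, of any size, with $|\pa^\alpha\Phi|\le C_\alpha\jx^{-\rho}$. The linearized equation has the Lagrangian $\cL_2(x,z)=\frac12\pa_z^2\cL(x,\Phi')(z,z)$. The energy criterion is the requirement that, for some $c>0$ and all $(u,\pa_tu)\in H^1\times L^2$,
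\begin{equation}\label{crit}
\cH_2[u]:=\int\Big(\pa_tu\,\frac{\pa\cL_2}{\pa(\pa_tu)}-\cL_2\Big)(x,u')\,dx\ge c\|u'\|_{L^2}^2 .
\end{equation}

\begin{thm}\label{thm2}
Assume \eqref{crit}, and assume that the linearization at $\Phi$ satisfies (H2). For every $k_0\ge1$ there is $N$ such that, if $D_N$ is sufficiently small, the Euler--Lagrange equation has a unique global smooth solution $\Phi+u$, $t\ge0$, with data $(\Phi+u_0,u_1)$. For all $t\ge0$ and $x\in\R^3$,
\[
\|u'(t)\|_{L^2}+\jx^{\gamma}\sum_{|\alpha|\le k_0}|\pa_x^\alpha u'(t,x)|\le CD_N .
\]
\end{thm}

\begin{remark}
With $\Phi=0$, Theorem \ref{thm2} applies to \eqref{example} whenever $-\Delta+1+V\ge c>0$. It also applies to $V=-\frac12\jx^{-7/4}$, which has infinitely many bound states.
\end{remark}

\begin{remark}
Linear equations with bound states are included, so no decay in time can hold in this generality. We do not describe the asymptotic behavior. Trapping metrics and Coulomb tails are not covered.
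\end{remark}

A bound state may radiate for an arbitrarily long time, so we do not try to bound high Sobolev norms on all of $\R^3$. We estimate the frequencies above $\la$ only in a ball whose radius $R$ is a large power of $\la$. By nontrapping, this part of the energy leaves the ball in a time slightly longer than $R$. It is replenished only by low frequencies and by incoming waves, and we show that both contributions are small. This gives high regularity up to a loss of $\jx^{\si}$ with $\si$ small. The argument needs $u'=O(\jx^{-\gamma})$ with $\gamma>1/2$. For a source which does not decay in time, the dispersive estimate gives only $\gamma=1/2$. We gain the rest by applying it to the angular oscillation of $u'$, and by bounding angular averages in $L^2$.

Several ingredients are known. We use the normal form of \cite{Sh}, and cubic corrections of energies as in \cite{De}, \cite{HITW}. The escape function follows \cite{Do}; see also \cite{MST}. Coefficients which decay in $|x|$ but not in $t$ are absorbed by an integrated local energy, as was done for massless quasilinear equations in \cite{MS}, \cite{Ya}. The estimate for incoming waves goes back to V. Enss \cite{En}. Incoming and outgoing decompositions have been used to prove smoothness of the nonradiating part of solutions of semilinear Schr\"odinger equations \cite{Tao}, \cite{So}.

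\bigskip

Section 2 fixes the calculus, and Section 3 contains two linear estimates. The bootstrap assumptions are made in Section 4 and improved in Sections 5 and 6. The theorems are proved in Section 7.

\section{Preliminaries}

After decreasing $\rho$ we may assume $\rho=\frac32+14\si$ with $0<\si\le\frac1{30}$. Set
\[
\gamma=\tfrac12+3\si,\qquad w=\jx^{-\frac{1+\si}2},\qquad\text{so that}\qquad
\jx^{-2}\le\jx^{-\rho}\le\jx^{-1-\gamma}\le\jx^{-2\gamma}\le w^2 .
\]
We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\R^3)$. Let $\La=(1-\Delta)^{1/2}$, and let $\nu(\xi)=-\xi/\jxi$ be the group velocity of $e^{it\La}$. We fix a smooth radial function $0\le\chi\le1$ with $\chi=1$ for $|x|\le1$ and $\chi=0$ for $|x|\ge2$.

For a parameter $R\ge1$ put $\zeta=\langle x/R\rangle^{-1}$. A \emph{weight} is a function $\mu=\zeta^a\jx^b$ with $a,b$ in a fixed bounded set. We say that $a\in S^s(\mu)$ if
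\[
|\pa_x^\alpha\pa_\xi^\beta a|\le C_{\alpha\beta}\,\mu(x)\jxi^{s-|\beta|},
\]
and that $a\in S^s_{sc}(\mu)$ if the right side has the extra factor $\jx^{-|\alpha|}$. We write $\Op(a)=a(x,D)$, use the same name for a class of symbols and its operators, and put $S^s(\delta\mu)=\delta S^s(\mu)$. The following standard facts \cite[Sections 18.4--18.6]{Ho3} hold uniformly in $R$. Each estimate involves finitely many seminorms.

\begin{itemize}
\item[(C1)] Let $a\in S^s(\mu)$ and $b\in S^{s'}(\mu')$. The symbol of $\Op(a)\Op(b)$ is $\sum_{|\alpha|<j}\frac1{\alpha!}\pa_\xi^\alpha aD_x^\alpha b$ modulo $S^{s+s'-j}(\mu\mu'')$, provided that $\pa_x^\alpha b\in S^{s'}(\mu'')$ for $|\alpha|=j$. Likewise $\Op(b)^*-\Op(\bar b)\in S^{s'-1}(\mu'')$ if $\pa_xb\in S^{s'}(\mu'')$.
\item[(C2)] If $a\in S^s(\mu)$, then $\|\mu'\Op(a)h\|\les\|\mu\mu'\La^sh\|$.
\item[(C3)] (Sharp G\aa rding inequality.) If $a\ge0$ belongs to $S^0(\mu^2)$ or to $S^0_{sc}(\mu^2\jx)$, then
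\[
\operatorname{Re}(\Op(a)h,h)\ge-C\|\mu h\|\,\|\mu\La^{-1}h\| .
\]
\end{itemize}
To obtain (C3), conjugate by $\mu\La^{-1/2}$ and apply \cite[Theorem 18.6.7]{Ho3}. We denote by $\cB^s$ the symbols which do not depend on the solution and which lie in $S^s(\jx^{-\rho})$, uniformly in $t$, together with all their $t$ derivatives.

\bigskip

For bilinear symbols we write $n\in\Sigma^s$ if
\begin{equation}\label{Sigma}
|\pa_\eta^\alpha\pa_\xi^\beta n(\eta,\xi)|\le C_{\alpha\beta}\jeta^{d_{\alpha\beta}}\jxi^{s-|\beta|}
\end{equation}
for some exponents $d_{\alpha\beta}$, and we set
\[
n[h_1,h_2]=(2\pi)^{-6}\iint e^{ix\cdot(\xi+\eta)}n(\eta,\xi)\hat h_1(\eta)\hat h_2(\xi)\,d\eta\, d\xi .
\]
For a large integer $d$, the symbol $n\jeta^{-2d}\jxi^{-2d}$ is the Fourier transform of a kernel with as many finite moments as we need. Hence $n[\cdot,\cdot]$ obeys H\"older's inequality in weighted $L^p$ spaces, $1\le p\le\infty$, with a fixed loss of derivatives. The same argument applies to linear Fourier multipliers. By Peetre's inequality,
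\begin{equation}\label{shift}
n\in\Sigma^s\quad\Longrightarrow\quad n(\eta,\xi+\eta)-n(\eta,\xi)\in\Sigma^{s-1}.
\end{equation}

\begin{lem}\label{phase}
For $\iota,\iota'\in\{+,-\}$ let $\Omega_{\iota\iota'}=\langle\xi+\eta\rangle-\iota\jeta-\iota'\jxi$. Then $1/\Omega_{\iota+}\in\Sigma^0$ and $1/\Omega_{\iota-}\in\Sigma^{-1}$.
\end{lem}

\begin{proof}
For vectors with $|a|\le|b|$ we have
\[
(\langle a\rangle+\langle b\rangle)^2-\langle a+b\rangle^2\ge2\big(\langle a\rangle\langle b\rangle-|a||b|\big)
\ge\frac{1+|a|^2+|b|^2}{\langle a\rangle\langle b\rangle}\ge\frac{\langle b\rangle}{\langle a\rangle}.
\]
So $\langle a\rangle+\langle b\rangle-\langle a+b\rangle\ge1/(4\langle a\rangle)$. This difference is also at least $1$ if $|a+b|\le|a|$. It follows that $|\Omega_{\iota\iota'}|\ge1/(4\jeta)$ for all signs. Since also $\Omega_{\iota-}\ge\jxi-\jeta$, we get $|\Omega_{\iota-}|\ge\jxi/(8\jeta^2)$. Finally $\Omega_{\iota+}\in\Sigma^0$ and $\Omega_{\iota-}\in\Sigma^1$ by \eqref{shift}, and the chain rule gives the claim.
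\end{proof}

We also use that the radial convolution kernel $\mathcal K_t$ of $\La^{-10}e^{it\La}$ satisfies
\begin{equation}\label{kernel}
|\mathcal K_t(x)|\les(1+t+|x|)^{-3/2},\qquad t\ge0 .
\end{equation}
For $|x|\le2t+1$ this is the usual dispersive estimate \cite[Section 7.2]{Ho}. For $|x|\ge2t+1$ it follows from two integrations by parts in $\xi$.

\section{Estimates for the linear flow}

\subsection{Incoming waves}

Fix $p\in S^0_{sc}(1)$ with $0\le p\le1$ such that $p=1$ when $|x|\ge1$, $|\xi|\ge1$ and $x\cdot\nu\le0$, and
\[
\operatorname{supp}p\subset\big\{|x|\ge\tfrac12,\ |\xi|\ge\tfrac12,\ x\cdot\nu\le\tfrac12|x||\nu|\big\}.
\]

\begin{lem}\label{inlin}
For $r\ge\frac12$ and $t\ge0$,
\[
\|1_{|x|\ge r}\Op(p)e^{it\La}h\|\les(r+t)^{-1-4\si}\|\jx^{1+4\si}h\| .
\]
\end{lem}

\begin{proof}
The part of $h$ supported in $|y|\ge(r+t)/10$ is handled by $L^2$ boundedness. For the other part, consider the kernel
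\[
(2\pi)^{-3}\int e^{i((x-y)\cdot\xi+t\jxi)}p(x,\xi)\,d\xi,\qquad |x|\ge r,\quad|y|\le(r+t)/10 .
\]
On the support of $p$ we have $|x-t\nu|^2\ge\frac12(|x|^2+t^2/5)$. So the gradient $x-y-t\nu$ of the phase has length at least $(|x|+t)/10$. Each integration by parts gains $(|x|+t)^{-1}\jxi^{-1}$. The kernel is therefore $O((|x|+t)^{-10})$, and its Hilbert--Schmidt norm on this region is $O((r+t)^{-7})$.
\end{proof}

\subsection{The escape function}

The characteristic roots of \eqref{eq} are
\begin{equation}\label{roots}
\tau_\pm=g^j\xi_j\pm\big(1+g^{jk}\xi_j\xi_k+(g^j\xi_j)^2\big)^{1/2}.
\end{equation}
Let $\tau^0_\pm\in\pm\jxi+\cB^1$ be their values at $z=0$, and let
\[
X=\pa_t-\pa_\xi\tau_+^0\cdot\pa_x+\pa_x\tau_+^0\cdot\pa_\xi=\pa_t+\nu\cdot\pa_x+\cB^0\cdot\pa_x+\cB^1\cdot\pa_\xi .
\]

\begin{lem}\label{escape}
There are a vector field $Y(x)\in S^0_{sc}(1)$, a real symbol $q\in Y(x)\cdot\nu(\xi)+\cB^0$ and constants $c_0>0$, $\xi_0\ge2$ such that $Xq\ge c_0w^2$ for $|\xi|\ge\xi_0$.
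\end{lem}

\begin{proof}
Let $r=|x|$ and $\hat x=x/r$. For $r\ge1$,
\[
Xr=\hat x\cdot\nu+O(r^{-\rho}),\qquad X^2r=r^{-1}\big(|\nu|^2-(\hat x\cdot\nu)^2\big)+O(r^{-\rho}).
\]
Put $\Gamma(r)=\exp(-\si^{-1}(r-r_0)^{-\si})$ for $r>r_0$ and $\Gamma=0$ otherwise. Then $\Gamma'\ge r^{-1-\si}\Gamma$. If $r_0$ is large and $|\xi|\ge1$, the symbol $q_0=\Gamma\,Xr$ satisfies
\[
Xq_0=\Gamma'(Xr)^2+\Gamma X^2r\ge\Gamma\big(r^{-1-\si}|\nu|^2-Cr^{-\rho}\big)\ge\tfrac14\Gamma r^{-1-\si}.
\]
Also $q_0\in Y\cdot\nu+\cB^0$ with $Y=\Gamma\hat x$.

Let $X^h$ be defined as $X$, with the $1$ in \eqref{roots} omitted. Its integral curves are null bicharacteristics. With $\chi_0=\chi(\cdot/2r_0)$, set
\[
q_1(t,x,\xi)=-\int_t^\infty\chi_0(x(t'))\,dt'
\]
along the curve through $(t,x,\xi)$. By (H2), for $|x|\le5r_0$ the integration extends over an interval of bounded length. So $q_1$ is smooth there and homogeneous of degree zero in $\xi$, and its derivatives are bounded on $|\xi|=1$, uniformly in $t$. Since $X^hq_1=\chi_0$,
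\[
X(\chi_0q_1)=\chi_0^2+q_1X^h\chi_0+O(|\xi|^{-2})1_{r\le4r_0}.
\]
For large $|\xi|$ this is at least $\frac12$ on $r\le2r_0$. It is bounded on $2r_0\le r\le4r_0$, where $Xq_0$ has a positive lower bound. Hence $q=q_0+\vartheta(1-\chi(\xi))\chi_0q_1$ has the required properties for small $\vartheta>0$.
\end{proof}

\section{Bootstrap assumptions}

Let $u$ be as in Theorem \ref{thm1}, and put
\[
\psi=\psi_+=\pa_tu+i\La u,\qquad \psi_-=\bar\psi,\qquad\text{so that}\quad\|\psi\|=\|u'\|\le\ep .
\]
The components of $u'$ are obtained from $\psi_\pm$ by Fourier multipliers of order at most zero.

We choose the constants in the following order. First $K$ is a large integer. Then $M\ge K/\si+2$ is an integer, and $N$ is an even integer with $\si N/2>M$. Then $A\ge1$ is large, and finally $\ep_0$ is small. We set
\[
\delta=A\ep,\qquad\ep_1=A^{1/2}\ep ,
\]
and we may assume that $\delta$ is as small as we wish and that $\delta^2\le\ep$. From now on implicit constants may depend on the equation and on $K,M,N$. They do not depend on $A$, $\ep$, $T$ or the parameters $\la,R$.

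On an interval $[0,T']\subset[0,T]$ we assume
\begin{equation}\label{boot}
|\psi(t,x)|\le\delta\jx^{-\frac12-4\si},\qquad\|\jx^{-\si}\psi(t)\|_{H^M}\le\delta .
\end{equation}
These bounds imply
\begin{equation}\label{low}
|\pa_x^\alpha\psi|\les\delta\jx^{-\gamma}\quad(|\alpha|\le K),\qquad\|\jx^{-\si}\psi\|_{H^K}\les\ep_1 .
\end{equation}
Indeed, the $C^{M-2}$ norm of $\psi$ on the unit ball around $x$ is $O(\delta\jx^\si)$, and we interpolate with the pointwise bound, using $K/(M-2)\le\si$. For the second estimate we interpolate between $L^2$ and $H^M$, using $K\le M/2$.

\bigskip

Every later use of \eqref{low} requires a number of derivatives which does not depend on $M$ or $N$. The reason is that all operators whose symbols involve $u$ will have orders and weights in a fixed range, and that the exponents $d_{\alpha\beta}$ in \eqref{Sigma} will not depend on $M$ or $N$. We take $K$ larger than $k_0$ plus this number. Estimates for $u$ and for symbols involving $u$ are understood to hold for the finitely many derivatives that are needed.

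Let $F=\pa_t^2u-\Delta u+u$, expressed through \eqref{eq} as a function of $(t,x,u',\nabla u')$. Write $F=F_1+F_2+F_3$, where $F_2+F_3$ is the same expression with the coefficients $G_\infty$, and $F_2$ is its quadratic part. By (H1) and \eqref{low},
\begin{equation}\label{Fbd}
\pa_t\psi_\pm=\pm i\La\psi_\pm+F,\qquad|\pa_x^\alpha F|\les\delta\jx^{-2\gamma},\qquad\|\jx^{\gamma-\si}\pa_x^\alpha F\|\les\ep_1 .
\end{equation}

\begin{lem}\label{nf}
We have $\psi=\phi+B$ and $(\pa_t-i\La)\phi=F_1+F_4$, where
\begin{gather}
|B|\les\ep\jx^{-1},\qquad\|\jx^{1/2}B\|\les\ep_1,\qquad\|\jx^3\phi(0)\|_{H^{11}}\les\ep,\label{Bbd}\\
\|\jx^{\frac32+13\si}F_1\|_{H^{11}}+\|\jx^{12\si}F_1\|_{W^{11,1}}\les\ep_1,\label{F1bd}\\
\|\jx^{1+4\si}F_4\|_{H^{11}}+\|\jx^{1/2}F_4\|_{W^{11,1}}\les\ep_1 .\label{F4bd}
\end{gather}
\end{lem}

\begin{proof}
Write $F_2=\sum n_{\iota\iota'}[\psi_\iota,\psi_{\iota'}]$ with $n_{\iota\iota'}\in\Sigma^1$. By Lemma \ref{phase}, $\tilde n_{\iota\iota'}=in_{\iota\iota'}/\Omega_{\iota\iota'}$ belongs to $\Sigma^1$. The equation for $\phi$ holds with
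\[
B=\sum\tilde n_{\iota\iota'}[\psi_\iota,\psi_{\iota'}],\qquad
F_4=F_3-\sum\big(\tilde n_{\iota\iota'}[F,\psi_{\iota'}]+\tilde n_{\iota\iota'}[\psi_\iota,F]\big).
\]
H\"older's inequality, \eqref{hyp} and \eqref{low} give \eqref{Bbd}.

Since $f(t,x,0)=0$, each derivative of $F_1$ is bounded by $\jx^{-\rho}$ times derivatives of $u'$. This gives the first bound in \eqref{F1bd}. The second follows because $\jx^{-3/2-\si}\in L^2$.

Each term of $F_4$ has three factors, if we count $F$ as $\jx^{-\gamma}$ times derivatives of $u'$, as in \eqref{Fbd}. Placing two factors in $\jx^{-\gamma}L^\infty$ and one in $\jx^\si L^2$ gives the weight $2\gamma-\si\ge1+4\si$ in $L^2$. Placing one in $\jx^{-\gamma}L^\infty$ and two in $\jx^\si L^2$ gives the weight $\gamma-2\si\ge\frac12$ in $L^1$.
\end{proof}

\begin{cor}\label{incoming}
If $m(\xi)$ lies in a bounded subset of $S^0(1)$, then $\|\jx^{3\si}\Op(p)m(D)\psi(t)\|\les\ep_1$.
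\end{cor}

\begin{proof}
Duhamel's formula and Lemmas \ref{inlin} and \ref{nf} give $\|1_{|x|\ge r}\Op(p)m(D)\phi(t)\|\les\ep_1r^{-4\si}$. We multiply by $r^{3\si}$ and sum over dyadic $r\ge\frac12$. The contribution of $B$ is bounded by \eqref{Bbd}.
\end{proof}

\section{Weighted energy estimates at high frequency}

For $\la\ge1$ we take $R=\la^{N/2}$ in the definition of $\zeta$, and we define
\[
m(\xi)=\Big(\frac{1+|\xi|^2}{\la^2+|\xi|^2}\Big)^{N/2},\qquad v=m(D)u,\qquad\Psi=m(D)\psi=\pa_tv+i\La v .
\]
Then $m\le\min(1,R^{-2}\jxi^N)\les m$ and $|\pa^\beta m|\les m\jxi^{-|\beta|}$, uniformly in $\la$.

\begin{prop}\label{high}
Under the assumptions \eqref{boot}, for all $\la\ge1$ and $t\le T'$,
\begin{equation}\label{highest}
\|\zeta\Psi(t)\|\les\ep_1R^{-\si}.
\end{equation}
Consequently $\|\jx^{-\si}\psi(t)\|_{H^M}\les\ep_1$.
\end{prop}

Terms of lower order will be absorbed by the following inequality. For a weight $\mu\le1$ and any $\vartheta>0$,
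\begin{equation}\label{absorb}
\|\mu\La^{-1}\Psi\|\le\vartheta\|\mu\Psi\|+C_\vartheta R^{-2}\ep .
\end{equation}
To see this, note that $\jxi^{-1}(1-\chi(\xi/\xi_1))$ is $O(1/\xi_1)$ in $S^0(1)$, while $\|\chi(D/\xi_1)\Psi\|\le C_{\xi_1}R^{-2}\ep$.

We write $h_1\equiv h_2$ if
\[
\|\zeta w^{-1}(h_1-h_2)\|\les\delta\|\zeta w\Psi\|+\|\zeta w\La^{-1}\Psi\| .
\]
Let $\vec\Psi=(\Psi,\bar\Psi)$ and $\cN=S^0(\delta w^2)+S^{-1}(w^2)$. The class $\cN$ is stable under composition with $S^0(1)$, and $\cN\vec\Psi\equiv0$ by (C2).

\subsection{Symbols which are linear in the solution}

Coefficients which are linear in $u$ decay only like $\jx^{-\gamma}$, so they do not belong to $\cN$. We remove them by using their oscillation in time. Let $\cO^s$ be the class of symbols
\[
\ell(t,x,\xi)=\sum_{\iota}\big(n_\iota(D,\xi)\psi_\iota\big)(t,x),\qquad n_\iota\in\Sigma^s\text{ independent of }t .
\]
Thus $\Op(\ell)h=\sum n_\iota[\psi_\iota,h]$. By \eqref{low} and \eqref{Fbd},
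\begin{equation}\label{O1}
\cO^s\subset S^s(\delta\jx^{-\gamma}),\qquad\pa_t\cO^s\subset\cO^s+S^s(\delta w^2).
\end{equation}

\begin{lem}\label{Olem}
Let $\ell\in\cO^s$.
\begin{itemize}
\item[(1)] $\Op(\ell)^*-\Op(\bar\ell)\in\cO^{s-1}$. If $a(\xi)\in S^{s'}(1)$, then $[a(D),\Op(\ell)]\in\cO^{s+s'-1}$.
\item[(2)] If $s=0$, there are $\ell^+\in\cO^0$ and $\ell^-\in\cO^{-1}$ such that
\[
\Op(\pa_t\ell^\pm)-i\La\Op(\ell^\pm)\pm i\Op(\ell^\pm)\La+\Op(\ell)\in S^0(\delta w^2).
\]
\end{itemize}
\end{lem}

\begin{proof}
The bilinear symbols of $\Op(\ell)^*$ and $\Op(\bar\ell)$ are $\overline{n_{-\iota}(-\eta,\xi+\eta)}$ and $\overline{n_{-\iota}(-\eta,\xi)}$. Those of the commutator are $(a(\xi+\eta)-a(\xi))n_\iota$. So (1) follows from \eqref{shift}.

For (2), define $\ell^\pm$ by the bilinear symbols $n_\iota/(i\Omega_{\iota\pm})$ and use Lemma \ref{phase}. All terms cancel except those in which $\pa_t\psi_\iota$ contributes $F$. These lie in $S^0(\delta w^2)$ by \eqref{Fbd}.
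\end{proof}

Put $\cC^s=\cB^s+\cO^s+S^s(\delta w^2)\subset S^s(\jx^{-\gamma})$. If $a$ and $b$ have orders $s$ and $s'$, and each is the sum of a Fourier multiplier and an element of $\cC^s$ or $\cC^{s'}$ respectively, then (C1) and Lemma \ref{Olem} give
\begin{equation}\label{Ccomp}
\Op(a)\Op(b)-\Op(ab)\in\cC^{s+s'-1}.
\end{equation}

\subsection{The equation for $v$}

Let $P=\pa_t^2-2g^j\pa_j\pa_t-g^{jk}\pa_j\pa_k+1$, with the coefficients evaluated at $(t,x,u')$.

\begin{lem}\label{filter}
$Pv\equiv(\cB^0+\cO^0)\vec\Psi$.
\end{lem}

\begin{proof}
The function $Pv$ is the sum of $m(D)f(t,x,u')$ and terms $[m(D),G(t,x,u')]\pa_ju'$, where $G$ is $2g^j$ or $g^{jk}$ and one component of $\pa_ju'$ is meant. Expand
\[
G=G(t,x,0)+\pa_zG_\infty(0)\cdot z+\tilde G,\qquad f=\pa_zf(t,x,0)\cdot z+f_2(z)+\tilde f,
\]
where $f_2$ is the quadratic part of $f_\infty$.

\medskip
\emph{Linear terms.} If $h(t,x)\in\cB^0$, then $[m(D),h]\,m(D)^{-1}\in\cB^{-1}$. This is the composition formula with the order function $m$, which is temperate uniformly in $\la$. Hence the first terms of both expansions contribute $\cB^0\vec\Psi$.

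\medskip
\emph{Quadratic terms.} The second terms give sums of $n[\psi_\iota,\psi_{\iota'}]$, where $n$ is
\[
m(\xi+\eta)e_1(\eta)e_2(\xi)\qquad\text{or}\qquad(m(\xi+\eta)-m(\xi))\,\xi_j\,e_1(\eta)e_2(\xi),\qquad e_1,e_2\in S^0(1).
\]
Let $\chi_1=\chi(8\eta/\jxi)$. On its support $|\eta|\le\jxi/4$, so
\[
\big|\pa_\eta^\alpha\pa_\xi^\beta\big(\chi_1n/m(\xi)\big)\big|\les\jeta\jxi^{-|\beta|}.
\]
On the support of $1-\chi_1$ we have $\jxi\le8|\eta|$, and so $m(\xi)+m(\xi+\eta)\les m(\eta)$. Using $\langle\xi+\eta\rangle^{-1}\les\jxi\jeta^{-1}$, we get
\[
\big|\pa_\xi^\alpha\pa_\eta^\beta\big((1-\chi_1)n/m(\eta)\big)\big|\les\jxi^{1+|\beta|}\jeta^{-|\beta|}.
\]
After exchanging $\xi$ and $\eta$ in the second piece, both pieces have the form $\cO^0\vec\Psi$. The exponents do not depend on $N$.

\medskip
\emph{Remainders.} Write $u'=y+y^\sharp$ with $y=\chi(D/\la)u'$. By (C2),
\begin{equation}\label{ysplit}
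\|\zeta wy^\sharp\|+\la^{-N}\sum_{|\alpha|\le N}\|\zeta w\pa^\alpha y\|\les\|\zeta w\Psi\| .
\end{equation}
We have $m(D)=\la^{-N}J\La^N$, where $J=\langle D/\la\rangle^{-N}$ and $\La^N$ is a differential operator. Both $J$ and $1-m(D)$ are polynomials in $\langle D/\la\rangle^{-2}$ with bounded coefficients and no constant term. They are therefore convolutions with kernels $\la^3k(\la x)$, where $\int\jx^{10}(|k|+|\nabla k|)\,dx\les1$. In particular $y$, $\nabla y$ and $m(D)\nabla u'$ are $O(\delta\jx^{-\gamma})$.

Fix a unit cube $Q$. Let $a_Q$ and $b_Q$ be the values of $\delta\jx^{-\gamma}$ and $\delta w^2$ at its center. By (H1), the functions
\[
(a_Qb_Q)^{-1}\tilde f(t,x,a_Qz),\qquad b_Q^{-1}\tilde G(t,x,a_Qz)
\]
vanish at $z=0$, and they are bounded with all derivatives for $x\in Q$, $|z|\les1$. Put $h=\tilde G(t,x,y)$. The mean value theorem and Moser's estimates \cite[Section 13.3]{Ta} give, on $Q$,
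\begin{align}
&|\tilde f(u')-\tilde f(y)|+a_Q|\tilde G(u')-h|\les b_Q|y^\sharp|,\qquad|h|+|\nabla h|\les b_Q,\label{cube1}\\
&\|\tilde f(y)\|_{H^N(Q)}+a_Q\|h\|_{H^N(Q)}\les b_Q\|y\|_{H^N(Q)}.\label{cube2}
\end{align}
Summing over the cubes and using \eqref{ysplit}, we find $m(D)\tilde f(u')\equiv0$. Next,
\begin{align*}
[m(D),\tilde G(u')]\pa_ju'={}&[m(D),\tilde G(u')-h]\pa_ju'+[m(D),h]\pa_jy^\sharp\\
&+\la^{-N}[J,h]\pa_j\La^Ny+\la^{-N}J[\La^N,h]\pa_jy .
\end{align*}
The first term is $\equiv0$ by \eqref{cube1}, because $\pa_ju'$ and $m(D)\pa_ju'$ are $O(a_Q)$ on $Q$. For the second and third terms, let $k_\la=\la^3k(\la\,\cdot)$ and integrate by parts:
\[
[k_\la*,h]\pa_j\varphi(x)=\int\big\{(\pa_jk_\la)(x-x')(h(x')-h(x))-k_\la(x-x')\pa_jh(x')\big\}\varphi(x')\,dx' .
\]
Since $|\nabla h|\les\delta w^2$, this gives $\|\zeta w^{-1}[k_\la*,h]\pa_j\varphi\|\les\delta\|\zeta w\varphi\|$, and \eqref{ysplit} applies. For the last term, Moser's commutator estimate and \eqref{cube1}, \eqref{cube2} give
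\[
\|[\La^N,h]\pa_jy\|_{L^2(Q)}\les\|h\|_{W^{1,\infty}(Q)}\|y\|_{H^N(Q)}+\|h\|_{H^N(Q)}\|\nabla y\|_{L^\infty(Q)}\les b_Q\|y\|_{H^N(Q)} .
\]
So this term is $\equiv0$ as well.
\end{proof}

We now pass to a first order equation. Evaluate the roots \eqref{roots} at $z=u'$. By Taylor's formula, $\tau_\pm=\tau^0_\pm+\tau^1_\pm+\tau^2_\pm$ with real summands. Here $\tau^1_\pm\in\cO^1$ is the term linear in $u'$ for the coefficients $G_\infty$, and $\tau_\pm^2,\pa_t\tau^2_\pm\in S^1(\delta w^2)$.

\begin{lem}\label{first}
There are a function $Z$ and symbols $b\in\cB^0$, $\ell\in\cO^0$ such that
\begin{gather}
\pa_tZ\equiv HZ,\qquad H=i\Op(\tau_+)+\Op(b+\ell),\label{Zeq}\\
Z-\Psi\in S^0(\jx^{-\gamma})\vec\Psi,\qquad\|\mu\Psi\|\les\|\mu Z\|+R^{-2}\ep\quad\text{for }\mu\in\{\zeta,\zeta w\}.\label{Zcomp}
\end{gather}
\end{lem}

\begin{proof}
Let $U=\pa_tv-i\Op(\tau_-)v$. Since $\tau_-(x,-\xi)=-\tau_+(x,\xi)$, we have $\bar U=\pa_tv-i\Op(\tau_+)v$. Also $v=(2i\La)^{-1}(\Psi-\bar\Psi)$. So $\vec U=(U,\bar U)$ is obtained from $\vec\Psi$ by a matrix symbol in $I+\cC^0$, whose determinant is $(\tau_+-\tau_-)/(2\jxi)\gtrsim1$. Applying the operator whose symbol is the inverse of this matrix at $z=0$, we obtain
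\begin{equation}\label{inv}
\vec\Psi\in(I+\cB^0)\vec U+\big(S^{-1}(1)+S^0(\delta)\big)\vec\Psi .
\end{equation}
We have $\tau_++\tau_-=2g^j\xi_j$ and $\tau_+\tau_-=-1-g^{jk}\xi_j\xi_k$. Hence, by \eqref{O1} and \eqref{Ccomp},
\[
(\pa_t-i\Op(\tau_+))U=Pv+\big(\Op(\tau_+\tau_-)-\Op(\tau_+)\Op(\tau_-)-i\Op(\pa_t\tau_-)\big)v\in Pv+\cC^0\vec\Psi .
\]
We insert Lemma \ref{filter}. In the terms $\cB^0\vec\Psi$ we use \eqref{inv}, and in the terms $\cO^0\vec\Psi$ we replace $\vec\Psi$ by $\vec U$. Both steps produce errors in $\cN\vec\Psi$. Thus
\[
\pa_tU\equiv HU+\Op(b_1+\ell_1)\bar U,\qquad\pa_t\bar U\equiv i\Op(\tau_-)\bar U+S^0(\jx^{-\gamma})\vec U,
\]
with $H$ as stated, $b_1\in\cB^0$ and $\ell_1\in\cO^0$. Define
\[
Z=U+\Op(d)\bar U,\qquad d=\frac{b_1}{i(\tau_+^0-\tau_-^0)}+\ell_1^-\in\cB^{-1}+\cO^{-1}.
\]
Then
\[
\pa_tZ-HZ\equiv\big\{\Op(b_1+\ell_1+\pa_td)+i\Op(d)\Op(\tau_-)-i\Op(\tau_+)\Op(d)\big\}\bar U .
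\]
The first summand of $d$ cancels $b_1$ modulo $\cN$. For the second summand we may replace $\tau_\pm$ by $\pm\jxi$ modulo $\cN$, and then it cancels $\ell_1$ by Lemma \ref{Olem}. This proves \eqref{Zeq}.

The first part of \eqref{Zcomp} holds by construction. From \eqref{inv} we get $\|\mu\Psi\|\les\|\mu Z\|+\|\mu\La^{-1}\Psi\|+\delta\|\mu\Psi\|$, and \eqref{absorb} gives the second part.
\end{proof}

\subsection{The multiplier}

Let $q$ be given by Lemma \ref{escape} and let $C_0=1+\sup|q|$. For a large integer $\kappa$, to be fixed in Lemma \ref{positive}, set
\[
a=\zeta^2(C_0-q)^\kappa\ge\zeta^2 .
\]
Expanding the power gives
\begin{equation}\label{asplit}
a=\sum_j\theta_j(x)a_j(\xi)+a',\qquad\theta_j\in S^0_{sc}(\zeta^2),\quad a_j\in S^0(1),\quad a'\in\zeta^2\cB^0,
\end{equation}
with a finite sum. Write $H=H_0+H_1$, where $H_0=i\Op(\tau_+^0)+\Op(b)$. Since the $\tau_+^k$ are real,
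\[
H_0+H_0^*\in\Op(b_0)+\cB^{-1},\qquad H_1+H_1^*\in\cO^0+S^0(\delta w^2),
\]
for some real $b_0\in\cB^0$. For a time dependent operator $\cM$, put
\[
\mathbf D\cM=\pa_t\cM+\cM H+H^*\cM=\pa_t\cM+[\cM,H]+(H+H^*)\cM .
\]

\begin{lem}\label{correct}
There is $\cM\in\Op(a)+S^0(\delta\zeta^2)$ such that $\mathbf D\cM\in\Op(Xa+b_0a)+\zeta^2\cN$.
\end{lem}

\begin{proof}
All equalities in this proof hold modulo $\zeta^2\cN$. Since $\pa_x^2a\in S^0(\zeta^2\jx^{-\rho})$ and $H_0-i\La\in\cB^1$, (C1) gives
\[
\pa_t\Op(a)+[\Op(a),H_0]+(H_0+H_0^*)\Op(a)=\Op(Xa+b_0a).
\]
Next, $H_1\in S^1(\delta\jx^{-\gamma})$. Its interaction with $a'$ lies in $\zeta^2\cN$. So do the commutators of $\theta_j$ with $H_1$ and $H_1^*$, because $\pa_x\theta_j\in S^0(\zeta^2\jx^{-1})$. By Lemma \ref{Olem}(1) there are $\ell_j\in\cO^0$ with
\[
[\Op(a),H_1]+(H_1+H_1^*)\Op(a)=\sum_j\theta_j\big([a_j(D),H_1]+(H_1+H_1^*)a_j(D)\big)=\sum_j\theta_j\Op(\ell_j).
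\]
Let $\cM=\Op(a)+\sum\theta_j\Op(\ell_j^+)$. We have $H-i\La\in S^1(\jx^{-\gamma})$, $H+H^*\in S^0(\jx^{-\gamma})$ and $[\theta_j,\La]\in S^0(\zeta^2\jx^{-1})$. Therefore
\[
\mathbf D\big(\theta_j\Op(\ell_j^+)\big)=\theta_j\big(\Op(\pa_t\ell_j^+)+[\Op(\ell_j^+),i\La]\big)=-\theta_j\Op(\ell_j)
\]
by Lemma \ref{Olem}(2). Adding these identities proves the lemma.
\end{proof}

\begin{lem}\label{positive}
Let $\mu=\zeta w$. If $\kappa$ is a sufficiently large constant, then
\[
\operatorname{Re}(\Op(Xa+b_0a)Z,Z)\le-\tfrac12\|\mu Z\|^2+C\|\mu\Psi\|\,\|\mu\La^{-1}\Psi\|+C\ep_1^2R^{-1-6\si}.
\]
\end{lem}

\begin{proof}
Put $\omega^2=\zeta^2\jx/(R^2+|x|^2)$. Then $\omega^2\in S^0_{sc}(\zeta^2\jx^{-1})$ and $\omega^2\les R^{-1-6\si}\jx^{6\si}$. For $|\xi|\ge1$, the choice of $p$ gives
\[
X\zeta^2=-\frac{2\zeta^2\,x\cdot\nu}{R^2+|x|^2}+O(\mu^2)\le2\omega^2p^2+C\mu^2 .
\]
By Lemma \ref{escape}, for $|\xi|\ge\xi_0$,
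\[
Xa+b_0a\le\Big(C-\frac{c_0\kappa}{2C_0}\Big)w^2a+2(2C_0)^\kappa\omega^2p^2,
\]
where $C$ does not depend on $\kappa$ or $\la$. We fix $\kappa$ so that the bracket is at most $-1$. For all $\xi$ we have $|Xa+b_0a|\les\zeta^2\jx^{-1}$. So, for a large constant $C_1$,
\[
e:=-Xa-b_0a+C_1\omega^2p^2+C_1\zeta^2\jx^{-1}\chi(\xi/\xi_0)\ge\mu^2\quad\text{everywhere}.
\]
By \eqref{asplit}, $e=e_1+e_2$ with real $e_1\in S^0_{sc}(\zeta^2\jx^{-1})$ and $e_2\in S^0(\zeta^2\jx^{-\rho})$. Choose $r_1$, independent of $\la$, with $|e_2|\le\mu^2/4$ for $|x|\ge r_1$. With $\chi_2=\chi(x/r_1)$,
\[
e-\tfrac12\mu^2=(1-\chi_2)\big(e_1-\tfrac34\mu^2\big)+\Big\{\chi_2\big(e-\tfrac12\mu^2\big)+(1-\chi_2)\big(e_2+\tfrac14\mu^2\big)\Big\}.
\]
Both summands are nonnegative. The first lies in $S^0_{sc}(\mu^2\jx)$ and the second in $S^0(\mu^2)$. Hence (C3) and \eqref{Zcomp} give
\[
\operatorname{Re}(\Op(e)Z,Z)\ge\tfrac12\|\mu Z\|^2-C\|\mu\Psi\|\,\|\mu\La^{-1}\Psi\| .
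\]
It remains to bound the two terms that were added to $e$. Modulo $S^{-1}(\mu^2)$, the operator $\Op(\omega^2p^2)$ equals $(\omega\Op(p))^*\omega\Op(p)$. By Corollary \ref{incoming} and \eqref{Zcomp},
\[
\|\omega\Op(p)Z\|^2\les R^{-1-6\si}\|\jx^{3\si}\Op(p)Z\|^2\les\ep_1^2R^{-1-6\si}.
\]
For the other term, $\zeta^2\jx^{-1}\chi(D/\xi_0)(Z-\Psi)\in S^{-1}(\mu^2)\vec\Psi$, while $\|\chi(D/\xi_0)\Psi\|\,\|Z\|\les R^{-2}\ep^2$.
\end{proof}

\subsection{Proof of Proposition \ref{high}}

Let $E(t)=\operatorname{Re}(\cM Z,Z)$. Applying (C3) to $a-\zeta^2\ge0$, and then \eqref{Zcomp} and \eqref{absorb}, we obtain
\begin{equation}\label{coerc}
c\|\zeta\Psi\|^2-CR^{-2}\ep^2\le E\le C\|\zeta\Psi\|^2 .
\end{equation}
Let $\mu=\zeta w$. By \eqref{Zeq} and Lemmas \ref{correct} and \ref{positive},
\[
E'\le-\tfrac12\|\mu Z\|^2+C\big(\delta\|\mu\Psi\|+\|\mu\La^{-1}\Psi\|\big)\|\mu\Psi\|+C\ep_1^2R^{-1-6\si}.
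\]
For small $\delta$, \eqref{Zcomp} and \eqref{absorb} turn this into the local energy inequality
\begin{equation}\label{le}
E'+c\|\zeta w\Psi\|^2\le C\ep_1^2R^{-1-6\si}.
\end{equation}
Put $L=R^{(1+\si)^2}$. Where $\jx\le R^{1+\si}$ we have $w^2\ge1/L$. Elsewhere $\zeta\le R/\jx\le R^{-\si}$, and there we use $\|\Psi\|\le\ep$. So
\[
E\le C\big(L\|\zeta w\Psi\|^2+R^{-2\si}\ep^2\big).
\]
Since $(1+\si)^2+2\si\le1+6\si$, inequality \eqref{le} becomes
\[
E'+\frac cLE\le\frac CL\,\ep_1^2R^{-2\si}.
\]
Initially $|E(0)|\les R^{-4}\|\psi(0)\|_{H^N}^2\les R^{-4}\ep^2$. Gronwall's inequality gives $E(t)\le C\ep_1^2R^{-2\si}$ for all $t\le T'$. With \eqref{coerc} this proves \eqref{highest}.

Finally, $\jx^{-\si}\les\zeta+R^{-\si}$, so $\|\jx^{-\si}m(D)\psi\|\les\ep_1\la^{-\si N/2}$. Let $P_\la$, $\la=1,2,4,\dots$, be inhomogeneous Littlewood--Paley projections. Then $\la^{-M}\La^MP_\la m(D)^{-1}$ is bounded in $S^0(1)$. Hence
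\[
\|\jx^{-\si}\psi\|_{H^M}\les\sum_\la\|\jx^{-\si}\La^MP_\la\psi\|\les\ep_1\sum_\la\la^{M-\si N/2}\les\ep_1 .
\]
This completes the proof. \qed

\section{Pointwise estimates}

\begin{prop}\label{point}
Under the assumptions \eqref{boot}, $|\psi(t,x)|\les\ep_1\jx^{-\frac12-4\si}$ for $t\le T'$.
\end{prop}

\begin{proof}
For $|x|\le4$ this follows from \eqref{low} and Sobolev embedding. Fix $t$ and $r\ge4$, and let $|x|=r$. Put $\chi_r=\chi(4\,\cdot/r)$. By Lemma \ref{nf}, $\psi(t)=B+\phi_0+\phi_1+\phi_2$, where $\phi_0=e^{it\La}\phi(0)$ and
\[
\phi_1=\int_0^te^{is\La}(1-\chi_r)(F_1+F_4)(t-s)\,ds,\qquad\phi_2=\int_0^te^{is\La}\chi_r(F_1+F_4)(t-s)\,ds .
\]
By \eqref{kernel} and \eqref{Bbd}, $|B(x)|+|\phi_0(x)|\les\ep r^{-1}$.

The source of $\phi_1$ is supported in $|y|\ge r/4$. We use $H^2\subset L^\infty$ for small $s$ and \eqref{kernel} for large $s$. The dividing point is $s=r$ for $F_1$ and $s=r^{1/3}$ for $F_4$. By \eqref{F1bd} and \eqref{F4bd},
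\[
|\phi_1(x)|\les\ep_1\big(r\cdot r^{-\frac32-13\si}+r^{-\frac12}r^{-12\si}+r^{\frac13}r^{-1}+r^{-\frac16}r^{-\frac12}\big)\les\ep_1r^{-\frac12-4\si}.
\]

For $\phi_2$ we estimate only the angular oscillation. The function $h=\La^{10}(\chi_r(F_1+F_4))$ is supported in $|y|\le r/2$. Since $12\si\le\frac12$, it satisfies $\|\langle y\rangle^{12\si}(|h|+|\nabla h|)\|_{L^1}\les\ep_1$. If $O$ is a rotation through an angle at most $\vartheta\le1$, then
\[
\|h\circ O-h\|_{L^1}\le\int_{|y|\le1/\vartheta}\vartheta|y||\nabla h|\,dy+2\int_{|y|\ge1/\vartheta}|h|\,dy\les\ep_1\vartheta^{12\si}.
\]
The propagator commutes with rotations, so \eqref{kernel} gives
\[
|\phi_2(Ox)-\phi_2(x)|\les\ep_1\vartheta^{12\si}\int_0^\infty(s+r)^{-\frac32}ds\les\ep_1\vartheta^{12\si}r^{-\frac12}.
\]

Take $\vartheta=r^{-1/3}$, and let $\mathcal S$ be the cap of angular radius $\vartheta$ around $x$ on the sphere of radius $r$. We have shown that $\psi(x)$ differs from the mean of $\psi$ over $\mathcal S$ by $O(\ep_1r^{-1/2-4\si})$. The cap has area comparable to $r^{4/3}$. By the trace inequality and \eqref{low}, the mean is bounded by
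\[
Cr^{-\frac23}\|\psi\|_{L^2(|y|=r)}\les r^{-\frac23}\|\psi\|_{H^1(r<|y|<r+1)}\les\ep_1r^{-\frac23+\si}.
\]
Since $5\si\le\frac16$, the proposition follows.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm1}]
Because $f(t,x,0)=0$, the function $u$ solves a homogeneous linear hyperbolic equation whose coefficients are bounded with all derivatives on $[0,T]\times\R^3$. The usual weighted energy estimate gives $\jx^3u'\in C([0,T];H^N)$. So the two norms in \eqref{boot} are continuous in time, and they are $O(\ep)$ at $t=0$.

If \eqref{boot} holds on $[0,T']$, Propositions \ref{high} and \ref{point} show that it holds there with $\delta=A\ep$ replaced by $CA^{1/2}\ep$. The constant $C$ does not depend on $A$ or $T'$. We choose $A$ so large that this bound and the initial bound are at most $\delta/2$, and then we choose $\ep_0$ small. By continuity \eqref{boot} holds on $[0,T]$. The estimate \eqref{concl} follows from \eqref{low}.
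\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Since $\Phi$ is a solution, $\Phi+u$ solves the Euler--Lagrange equation of $\cL$ exactly when $u$ solves that of
\[
\tilde\cL(x,z)=\cL(x,\Phi'+z)-\cL(x,\Phi')-\pa_z\cL(x,\Phi')\cdot z=\cL_2(x,z)+O(|z|^3).
\]
All derivatives of $\tilde\cL-\cL_\infty$ are $O(\jx^{-\rho})$. Testing \eqref{crit} with $u=0$ and arbitrary $\pa_tu$ shows that the coefficient of $(\pa_tu)^2$ in $\cL_2$ is uniformly positive. Testing it with $\pa_tu=0$ and rapidly oscillating $u$ shows that the part of $-\cL_2$ which is quadratic in $\nabla u$ is uniformly positive definite. After division by the coefficient of $\pa_t^2u$, the equation therefore has the form \eqref{eq}, and it satisfies (H1) and (H2) for some small $z_*$.

The conserved energy of $\tilde\cL$ is $\cH_2[u]+O(\|u'\|_{L^\infty}\|u'\|^2)$. After decreasing $z_*$, it is comparable to $\|u'\|^2$ whenever $|u'|\le z_*$. Hence $\|u'(t)\|\le C_2D_N$, with a fixed $C_2\ge1$, on any interval $[0,T]$ on which the solution is smooth and $|u'|\le z_*$.

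By the local theory \cite[Sections 16.1--16.3]{Ta}, there is a unique $H^\infty$ solution. It can be continued as long as $u'$ stays in a compact subset of $\{|z|<z_*\}$ and the first derivatives of $u'$ stay bounded. Theorem \ref{thm1} with $\ep=C_2D_N$ gives $|u'|+|\nabla u'|\le C\ep\le z_*/2$ on every such interval, and the equation then bounds $\pa_tu'$. So the solution is global, and \eqref{concl} holds for all $t\ge0$.
\end{proof}

\end{document}
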